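\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\bf Example}
\numberwithin{equation}{section}

\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Qpa}{\mathbb Q_p^{\textup{alg}}}
\newcommand{\Ka}{K^{\textup{alg}}}
\newcommand{\tors}{\textup{tors}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\bP}{\mathbf P}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\trd}{\operatorname{trdeg}}

\begin{document}
\title[Mordell--Lang for kernels of arithmetic Manin maps]
{The Mordell--Lang property for the kernels\\ of arithmetic Manin maps}
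\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10, 14G20, 11J95, 12H05}

\begin{abstract}
We prove the Mordell--Lang property for the kernel of the arithmetic Manin maps ($\delta$-characters) of an arbitrary abelian scheme over a ramified ring of Witt vectors. All solutions in $\Cp$ are allowed, and the number of cosets is bounded independently of $p$. More generally, we describe the intersection of a subvariety of an abelian variety over $\Cp$ with any subgroup whose logarithms span a finite dimensional space over $\Qpa$. Finiteness can fail only along cosets and along subvarieties that descend to $\Qpa$. In particular, Chabauty's finiteness theorem holds in every rank for each curve of genus at least $2$ that does not descend to $\Qpa$. The main tool is an unconditional inequality of Schanuel type for $p$-adic abelian logarithms.
\end{abstract}

\maketitle

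\tableofcontents

\section{Introduction}

The differential operators that Manin attached to an abelian variety over a function field are tools for proving finiteness theorems. Their kernels are in general uncountable. Nevertheless, in the absence of a constant part, these kernels meet any subvariety in finitely many cosets. This is how Buium \cite{Bu92} and Hrushovski \cite{Hr96} proved the geometric Mordell--Lang conjecture in characteristic zero.

Buium then constructed arithmetic Manin maps, or $\delta$-characters, in which the derivative is replaced by a Fermat quotient \cite{Bu95}. Buium and Miller \cite{BM20,BM21} extended these maps to ramified points and to several Frobenius automorphisms, and described their kernels for elliptic curves. The purpose of this paper is to prove the Mordell--Lang theorem for these arithmetic kernels.

Let $R$ be the completed ring of integers of the maximal unramified extension of $\Qp$. Let $R_\pi$ be a finite extension of $R$ and $\Phi$ a non-empty family of Frobenius automorphisms, as in \cite{BM21}. Let $\cA$ be an abelian scheme over $R_\pi$ and set $A=\cA\otimes\Cp$. Each $\delta$-character of $\cA$ induces a homomorphism $A(\Cp)\to\Cp$. We write $A^\sharp$ for the intersection of the kernels of these homomorphisms; cf. Definition \ref{kernel}. This group contains all torsion points and can have infinite dimension over $\Qp$.

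\begin{maintheorem}\label{main}
For all $g$ and $D$ there is a constant $c=c(g,D)$ with the following property. Let $p$ be odd and let $\cA/R_\pi$ have relative dimension $g$. Let $X\subset A$ be an irreducible closed subvariety, and assume that $A$ and $X$ have degree at most $D$ for some ample line bundle. Then for every subgroup $\Gamma_0\subset A(\Cp)$ of finite rank $\rho$ the set
$$X(\Cp)\cap(A^\sharp+\Gamma_0)$$
is covered by at most $c^{1+\rho}$ cosets contained in $X$.
\end{maintheorem}

The constant does not depend on $p$, $\pi$ or $\Phi$. There is no hypothesis on the Newton polygon of $\cA$. There is also no isotrivial exception: $A$ and $X$ may be defined over a number field. For example, on a curve of genus $g\geq2$ with good reduction, the number of $\Cp$-points at which the $\delta$-characters of the Jacobian take prescribed values is bounded in terms of $g$ alone.

\subsection{Background}
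For groups of finite rank the Mordell--Lang conjecture is a theorem of Faltings and Hindry \cite{Fa94,Hi88}. Its uniform version is due to Gao, Ge and K\"uhne \cite{GGK}. Arithmetic jet spaces gave an explicit Manin--Mumford bound in \cite{Bu96}. More recently Dogra and Pandit used them to obtain an explicit Mordell--Lang bound when the rank is less than the genus \cite{DP25}. For applications to the Zilber--Pink conjecture see \cite{DP26,DS26}.

Much less is known about $p$-adic analytic subgroups, which have uncountable rank. Chabauty's theorem \cite{Ch41} treats groups of dimension less than the genus. Restriction of scalars, studied by Siksek \cite{Si13} and Dogra \cite{Do19}, reaches dimension $d(g-1)$ over a field of degree $d$, under conditions on the conjugates of the Jacobian. Hrushovski \cite{Hr01} proved the Mordell--Lang property for the kernel of an integral polynomial without cyclotomic factors in a field automorphism that fixes $A$. His theorem applies to the unramified part of $A^\sharp$ when $A$ descends to a finite extension of $\Qp$.

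Thus in the earlier results the rank is finite, or the dimension is small, or a power of Frobenius fixes $A$. None of these conditions holds for $A^\sharp$ in general.

\subsection{Framework of this paper}
We view $\Cp$ as a function field whose field of constants is $\Qpa$. This is a dense subfield, so no non-zero continuous derivation kills it. However, any finitely many values of analytic functions with algebraic coefficients lie in a subfield that carries a derivation obeying the chain rule, with constants exactly $\Qpa$. Hence theorems of Ax--Schanuel type, which usually concern functions, give information about $p$-adic \emph{numbers}. A count of transcendence degrees then shows that the points we are interested in generate a group of bounded rank modulo constants. Finally, Weil's theorem on the eigenvalues of Frobenius shows that $A^\sharp$ has no constant points other than torsion.

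Several of the ideas come from elsewhere. Derivations adapted to analytic functions were used for the complex exponential by Kirby \cite{Ki10}, following Wilkie. The combination of a Schanuel inequality with the Mordell--Lang theorem appears in Zilber's work on raising to powers \cite{Zi03}. The functional inequality that we need belongs to the line of \cite{Ax72,An92,Ga20}, and our proof of it follows Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.

\subsection{Terminology}
A {\bf coset} is a translate of an abelian subvariety. The {\bf rank} of an abelian group $\Gamma$ is $\dim\Gamma\otimes\mathbb Q$. A variety over $\Cp$ {\bf descends} to a subfield if it has a model over that subfield. We write $X\cap\Gamma$ for $X(\Cp)\cap\Gamma$.

Throughout, $k$ is a closed subfield of $\Cp$ and $\kappa$ is its algebraic closure in $\Cp$. The two cases of interest are $k=\Qp$ and the fixed field of a Frobenius automorphism. Let $A$ be an abelian variety over $\Cp$, with logarithm $\log:A(\Cp)\to\Lie A$. The {\bf $\kappa$-rank} of a subgroup $\Gamma\subset A(\Cp)$ is the dimension of the $\kappa$-linear span of $\log\Gamma$. For instance, the division hull of the $p$-adic closure of a finitely generated group has finite $\kappa$-rank.

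We denote by $A_0$ the largest abelian subvariety of $A$ that descends to $\kappa$. Its model over $\kappa$ is unique. We call $A^c:=A_0(\kappa)$ the group of {\bf constant points}.

\subsection{Main results}
Here $p$ is any prime and $A$ is any abelian variety over $\Cp$, with arbitrary reduction. Our first result is the $p$-adic counterpart of the geometric Mordell--Lang theorem.

\begin{theorem}\label{structure}
Let $X\subset A$ be a closed subvariety and let $\Gamma\subset A(\Cp)$ have finite $\kappa$-rank. Then there are finitely many points $a_i\in A(\Cp)$, abelian subvarieties $B_i\subset A$, and closed subvarieties $Y_i\subset A_0$ defined over $\kappa$, such that $a_i+B_i+Y_i\subset X$ and
$$X\cap\Gamma\subset\bigcup_i\big(a_i+B_i(\Cp)+Y_i(\kappa)\big).$$
\end{theorem}

The $Y_i$ cannot be omitted, since $A^c$ itself has finite $\kappa$-rank. When there are few constant points, only cosets remain and their number is bounded uniformly. Write $\widetilde\Gamma$ for the division hull of $\End(A)\cdot\Gamma$.

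\begin{theorem}\label{uniform}
For all $g$ and $D$ there is a constant $c=c(g,D)$ with the following property. Let $A$ have dimension $g$, let $X\subset A$ be irreducible, and assume both have degree at most $D$ for some ample line bundle. Let $\Gamma$ have finite $\kappa$-rank $r$, and assume that $\widetilde\Gamma\cap A^c$ has finite rank $s$. Then $X\cap\Gamma$ is covered by at most $c^{1+r+s}$ cosets contained in $X$.
\end{theorem}

Theorem \ref{main} will be deduced from this. For curves we obtain an extension of Chabauty's theorem. If $J$ is an abelian variety over $\Qpa$, let $h(J)$ be the least dimension of an abelian variety that surjects onto every Galois conjugate of $J$ over $\Qp$.

\begin{theorem}\label{curves}
Let $X/\Cp$ be a smooth projective curve of genus $g\geq2$, embedded in its Jacobian $J$ by a divisor of degree $1$. Let $\Gamma\subset J(\Cp)$ be a subgroup whose logarithms span a $\Qp$-linear space of finite dimension $r$.

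1) If $X$ does not descend to $\Qpa$ then $X\cap\Gamma$ is finite.

2) If no non-zero abelian subvariety of $J$ descends to $\Qpa$ then
$$\#(X\cap\Gamma)\leq(16g^2+32g+184)(20g)^{\rho},\qquad \rho=2g^2(2r+3).$$
If in addition $\End(J)=\mathbb Z$, one can take $\rho=2r+3$.

3) If $X$ descends to $\Qpa$ and $r<1+\frac{g-1}{g}h(J)$ then $X\cap\Gamma$ is finite.
\end{theorem}

Since $h(J)\geq g$, Part 3 contains Chabauty's condition $r<g$. It gives $r\leq d(g-1)$ when $J$ has $d$ conjugates with pairwise no common isogeny factor. The local step in its proof is Dogra's \cite{Do19}. Parts 1 and 2 have no condition on $r$.

All of this rests on the following inequality. For $P\in A(\Cp)$ let $\langle P\rangle$ be the smallest abelian subvariety $B$ such that $P\in B(\Cp)+A^c+A_\tors$.

\begin{theorem}\label{schanuel}
Let $A$ be defined over a field $L$ with $\kappa\subset L\subset\Cp$, and let $P\in A(\Cp)$ satisfy $\langle P\rangle\neq0$. Then
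$$\trd_\kappa L(P,\log P)\geq\dim\langle P\rangle+1.$$
\end{theorem}

Our proofs use the theorems of Faltings and of Gao--Ge--K\"uhne and do not reprove them. Also, Theorem \ref{main} concerns the joint kernel of the $\delta$-characters. The kernel of a single partial $\delta$-character can contain all unramified points \cite[Sec. 7.6]{BM21}, and then the Mordell--Lang property fails for its powers.

\subsection{Leitfaden}
Section \ref{sconst} collects preliminaries. In Section \ref{sschanuel} we prove Theorem \ref{schanuel}. In Section \ref{srank} we bound ranks and prove Theorems \ref{structure} and \ref{uniform}. Section \ref{sdelta} treats $\delta$-characters and contains the proof of Theorem \ref{main}. Section \ref{scurves} is devoted to curves.

\section{Points modulo constants}\label{sconst}

Every point of $A(\Cp)$ has a positive multiple in any given neighborhood of the origin \cite{Co89,Za96}. So the formal logarithm extends uniquely to a homomorphism $\log:A(\Cp)\to\Lie A$. It is functorial in $A$ and its kernel is $A_\tors$. Since finite extensions of $k$ are complete, $\log A^c$ lies in $(\Lie A_0)(\kappa)$.

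We will use freely the following rigidity property. If abelian varieties are defined over an algebraically closed subfield of $\Cp$, then so are their abelian subvarieties, their torsion points, and the homomorphisms between them.

Set
$$\cV(A):=A(\Cp)/(A^c+A_\tors).$$
This is a $\mathbb Q$-vector space and an additive functor of $A$. By Poincar\'e reducibility the functor is exact. So $\cV(B)\subset\cV(A)$ for an abelian subvariety $B$, and there is a smallest $B$ such that $\cV(B)$ contains the class of a given point $P$. This is the variety $\langle P\rangle$.

\begin{lemma}\label{basic}
Let $P\in A(\Cp)$ and let $f:A\to A'$ be a homomorphism.

1) We have $f(\langle P\rangle)=\langle f(P)\rangle$. The class of $f(P)$ in $\cV(A')$ depends only on the restriction of $f$ to $\langle P\rangle$.

2) If $A$ is defined over an algebraically closed field $L\supset\kappa$, then so is the coset $P+\langle P\rangle$.
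\end{lemma}

{\it Proof}. Part 1 follows from the exactness of $\cV$. Part 2 holds because the coset contains a point of $A^c+A_\tors\subset A(L)$. \qed

\medskip

We will need two results from the literature. The first includes the theorem of Faltings and Hindry.

\begin{theorem}[{\cite[Thm. 1.1]{GGK}}]\label{ggk}
For all $g,d$ there is a constant $c_0(g,d)$ with the following property. Let $A$ be a polarized abelian variety of dimension $g$ over an algebraically closed field of characteristic zero. Let $X\subset A$ be an irreducible closed subvariety of degree $d$, and let $\Gamma$ be a subgroup of finite rank $\rho$. Then $X\cap\Gamma$ is covered by at most $c_0(g,d)^{1+\rho}$ cosets contained in $X$.
\end{theorem}

\begin{theorem}[{\cite[Thm. 1.2]{Yu23}}]\label{yu}
Let $X$ be a curve of genus $g\geq2$ over an algebraically closed field of characteristic zero, and assume $X$ does not descend to $\mathbb Q^{\textup{alg}}$. Embed $X$ in its Jacobian by a divisor of degree $1$. Then $X$ contains at most $(16g^2+32g+184)(20g)^\rho$ points of any subgroup of rank $\rho$.
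\end{theorem}

\section{A Schanuel inequality in $\Cp$}\label{sschanuel}

\subsection{Analytic derivations}

\begin{lemma}\label{derivation}
Let $k'$ be a finite extension of $k$, let $\mathfrak A$ be a $k'$-affinoid algebra, and let $\textup{ev}:\mathfrak A\to\Cp$ be a $k'$-algebra homomorphism. Let $F\subset\Cp$ be the algebraic closure of the field generated by its image. Then $F$ has a derivation $\partial$, with field of constants $\kappa$, such that $\partial\circ\textup{ev}$ factors through the module $\Omega^f_{\mathfrak A/k'}$ of analytic differentials.
\end{lemma}

{\it Proof}. The image $\mathfrak B$ of $\textup{ev}$ is an affinoid domain. By Noether normalization it is finite over a Tate subalgebra $\mathfrak T=k'\langle z_1,\ldots,z_d\rangle$. Choose $c_1,\ldots,c_d\in\mathbb Z_p$ linearly independent over $\mathbb Q$ and set
$$\partial=\sum_i c_iz_i\frac{\partial}{\partial z_i}.$$
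This derivation of $\mathfrak T$ extends uniquely to $F$.

Let $u,v\in\mathfrak T$ be non-zero with $\partial(u/v)=0$, so that $v\partial u=u\partial v$. Let $z^a$ and $z^b$ be the least monomials of $u$ and $v$ in the degree-lexicographic order. Comparing least terms gives $\sum c_ia_i=\sum c_ib_i$, hence $a=b$. Choose $\lambda\in k'$ such that $z^a$ does not occur in $u-\lambda v$. The same argument shows that $u-\lambda v=0$. So the constants of $\operatorname{Frac}\mathfrak T$ are $k'$, and those of its algebraic closure $F$ are $\kappa$.

If $b_1,\ldots,b_n$ generate $\mathfrak B$ as a $\mathfrak T$-module, then $\partial\mathfrak B$ lies in the finite module $\mathfrak B+\sum\mathfrak B\,\partial b_j$. Every $k'$-derivation of $\mathfrak A$ into a finite module factors through $\Omega^f_{\mathfrak A/k'}$; cf. \cite[Sec. 3.6]{FP04}. \qed

\subsection{A differential inequality}
The field $\kappa$ is algebraically closed, has characteristic zero, and has the cardinality of the continuum. For the rest of this section we fix an abstract isomorphism $\kappa\simeq\mathbb C$, so that varieties over $\kappa$ have complex analytifications.

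Let $Y$ be a smooth irreducible affine variety over $\kappa$ and let $m\geq1$. Let $\Theta$ be an $m\times m$ matrix and $\eta$ a column of regular $1$-forms on $Y$, with $d\Theta+\Theta\wedge\Theta=0$ and $d\eta+\Theta\wedge\eta=0$. The germs at a point of holomorphic solutions of
\begin{equation}\label{system}
dx+\Theta x=\eta
\end{equation}
form an affine space of dimension $m$. The group $\pi_1(Y)$ acts on it by affine maps. We say that (\ref{system}) has {\bf full monodromy} if the Zariski closure of the image of $\pi_1(Y)$ contains all translations.

The next statement is a variant of \cite[Thm. A]{BCFN}. We adapt the proof given there.

\begin{proposition}\label{differential}
Assume that (\ref{system}) has full monodromy. Let $(F,\partial)$ be a differential field containing $\kappa(Y)$, with field of constants $\kappa$. Let $x\in F^m$ satisfy $\partial x+\Theta(\partial)x=\eta(\partial)$. Then $\trd_\kappa\kappa(Y)(x)\geq m+1$.
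\end{proposition}

Here $\Theta(\partial)$ denotes contraction with $\partial$, and $\kappa(Y)$ need not be stable under $\partial$.

\medskip

{\it Proof}. Passing to a Picard--Vessiot extension, which has the same constants, we may assume that there is $M\in\textup{GL}_m(F)$ with $\partial M+\Theta(\partial)M=0$. Let $G$ be the group of affine maps of $\kappa^m$ and $\mathfrak g$ its Lie algebra. Put
$$\gamma=\begin{pmatrix}M&x\\0&1\end{pmatrix},\qquad
\Xi=\begin{pmatrix}\Theta&-\eta\\0&0\end{pmatrix},\qquad
\varpi=\gamma^{-1}(d\gamma+\Xi\gamma)\in\mathfrak g\otimes\Omega_{F/\kappa}.$$
Then $\varpi(\partial)=0$ and $d\varpi+\varpi\wedge\varpi=0$.

\medskip

{\it Step 1}. By Cartan's formula the Lie derivative along $\partial$ kills the entries of $\varpi$. Apply it to an $F$-linear relation of minimal length among these entries, normalized to have one coefficient equal to $1$. We find that the coefficients are constants. Hence we can write
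$$\varpi=\sum_je_j\varpi_j,$$
where the $e_j\in\mathfrak g$ are linearly independent over $\kappa$ and the forms $\varpi_j$ are linearly independent over $F$. Let $\mathfrak h$ be the span of the $e_j$.

Let $W\subset Y\times G$ be the irreducible subvariety with function field $\kappa(Y)(\gamma)$. On a smooth dense open set $W^\circ$, the form $\varpi$ maps each tangent space onto $\mathfrak h$. The equation $d\varpi+\varpi\wedge\varpi=0$ then shows that $\mathfrak h$ is a Lie subalgebra. Let $H\subset G(\mathbb C)$ be the corresponding connected Lie subgroup, which need not be closed.

\medskip

{\it Step 2}. Let $\gamma_0$ be a multivalued holomorphic $G$-valued solution of $d\gamma_0+\Xi\gamma_0=0$ on $Y$. On the universal cover of $W^\circ$ the function $f=\gamma_0^{-1}\gamma$ satisfies $f^{-1}df=\varpi$. Choose $\gamma_0$ so that $f=1$ at a base point. Then $f$ takes its values in $H$. So $H$ contains the monodromy group $\Lambda$ of $\gamma_0$ on $W^\circ$.

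Since $W^\circ\to Y$ is dominant, the image of $\pi_1(W^\circ)$ has finite index in $\pi_1(Y)$. Therefore the Zariski closure of $\Lambda$ contains all translations.

\medskip

{\it Step 3}. Write elements of $\mathfrak g$ as pairs $(N,v)$, with $N$ a matrix and $v$ the last column. We claim that the map $\mathfrak h\to\kappa^m$, $(N,v)\mapsto v$, is surjective.

Let $U=\{u\mid(0,u)\in\mathfrak h\}$. The normalizer of $\mathfrak h$ is Zariski closed and contains $\Lambda$, so it contains all translations. Hence $N\kappa^m\subset U$ for every $(N,v)\in\mathfrak h$. So $H$ lies in the algebraic group of affine maps whose linear part is the identity modulo $U$. On that group the translation part is a homomorphism $\tau$ to $\kappa^m/U$. The image $\tau(H)$ is the linear subspace $d\tau(\mathfrak h)$, and it contains the Zariski dense set $\tau(\Lambda)$. Thus $d\tau(\mathfrak h)=\kappa^m/U$, and the claim follows.

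\medskip

{\it Step 4}. The last column of $\varpi$ is $M^{-1}(dx+\Theta x-\eta)$. By Steps 1 and 3 its entries are linearly independent over $F$. So the $m$ entries of $dx+\Theta x-\eta$ are linearly independent in $\Omega_{\kappa(Y)(x)/\kappa}\otimes F$. They are killed by contraction with $\partial$. This contraction is non-zero, because full monodromy forces $\dim Y\geq1$ and the constants are $\kappa$. Hence the space has dimension at least $m+1$. \qed

\subsection{The equation of the logarithm}
Let $\cB\to S$ be an abelian scheme of relative dimension $n$ over a smooth variety over $\kappa$, and let $\mathcal E$ be its universal vector extension. The bundle $\mathcal H=\Lie\mathcal E$ has rank $2n$ and carries the Gauss--Manin connection $\nabla$. The kernel of the complex exponential $\mathcal H\to\mathcal E$ is the local system $H_1(\cB_s,\mathbb Z)$, which spans the flat sections.

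So if $\operatorname{Log}$ is a local inverse of the exponential, the $\mathcal H$-valued $1$-form
$$\vartheta:=\nabla\operatorname{Log}$$
on the total space of $\mathcal E$ does not depend on the branch. This form is algebraic. Indeed, it is the Maurer--Cartan form on vertical vectors, and its kernel is the canonical algebraic connection on $\mathcal E$; cf. \cite{MM74}, \cite[Appendix]{BP10}, \cite{FM22}.

Let $Q$ be a section of $\cB$ and $\widetilde Q$ a lift of $Q$ to $\mathcal E$. The branches of $\operatorname{Log}\widetilde Q$ are solutions of
\begin{equation}\label{logeq}
\nabla x=\widetilde Q^*\vartheta.
\end{equation}
The following lemma is a standard consequence of Andr\'e's work \cite{An92}.

\begin{lemma}\label{monodromy}
Assume that the generic point of $S$ is given by a point $s\in S(\Cp)$, and that $\langle Q(s)\rangle=\cB_s$. Then (\ref{logeq}) has full monodromy.
\end{lemma}

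{\it Proof}. The $1$-motive $[\mathbb Z\to\cB]$ defined by $Q$ gives an admissible variation of mixed Hodge structure
$$0\to\mathbb V\to\mathbb E\to\mathbb Q(0)\to0,\qquad\mathbb V=H_1(\cB/S,\mathbb Q).$$
Its monodromy is the affine monodromy of (\ref{logeq}). Passing to a finite \'etale cover, we may assume that the Zariski closure $G$ of the monodromy group is connected. Work at a Hodge generic point and let $U\subset\mathbb V$ be the group of translations in $G$.

By \cite[Thm. 1]{An92}, $G$ is normal in the Mumford--Tate group. So $U$ is a Hodge substructure invariant under monodromy. It therefore comes from an abelian subscheme, and we let $\cB'$ be the quotient of $\cB$ by this subscheme.

The group $G/U$ is the algebraic monodromy group of $\mathbb V$, which is reductive \cite[4.2]{De71}. Since $U$ acts trivially on $\mathbb E/U$, the local system $\mathbb E/U$ splits. By the theorem of the fixed part, its flat sections form a constant subvariation. This is an extension of $\mathbb Q(0)$ by the homology of the fixed part of $\cB'$, and $\mathbb E/U$ is its push-out. This means that the image of $Q$ in $\cB'$ is the sum of a constant section and a torsion section.

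By Lemma \ref{basic} and the hypothesis, $\cB'=0$. So $U=\mathbb V$. \qed

\subsection{Proof of Theorem \ref{schanuel}}
We may assume $L$ is algebraically closed. Let $B=\langle P\rangle$ and $n=\dim B$. Subtracting an element of $A^c+A_\tors$ from $P$ does not change the field $L(P,\log P)$. So we may assume $A=B$.

Choose a smooth affine variety $S$ over $\kappa$, an abelian scheme $\cB\to S$, and a point $s\in S(L)$ over the generic point of $S$, such that $\cB_s=B$. After shrinking $S$ we can choose the following data.

1) Bases of $\mathcal H$ and $\Lie\cB$ in which $\mathcal H\to\Lie\cB$ is the projection onto the first $n$ coordinates. We write $\nabla=d+\Theta$.

2) An affine open set $\cB^\circ$ containing the zero section, and functions $T=(T_1,\ldots,T_n)$ that cut out the zero section and define an \'etale map $\cB^\circ\to S\times\mathbb A^n$.

3) A section $\sigma:\cB^\circ\to\mathcal E$ that preserves the zero section. We put $\eta=\sigma^*\vartheta$.

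\medskip

Let $\lambda$ be the Taylor series in $T$ of the branch of $\operatorname{Log}\circ\sigma$ that vanishes on the zero section. It satisfies
\begin{equation}\label{lambda}
d\lambda+\Theta\lambda=\eta.
\end{equation}
Since $\Theta$ comes from $S$, the series $\partial\lambda/\partial T_i$ is the coefficient of $dT_i$ in $\eta$. So $\lambda\in\mathcal O(S)[[T]]^{2n}$, and (\ref{lambda}) is an identity of formal series. The first $n$ entries of $\lambda$ are the formal logarithm of $\cB$.

We now return to the $p$-adic topology. All our data are defined over a finite extension $k'$ of $k$. Choose a $k'$-affinoid domain $\mathcal U$ in $S$ that contains $s$. For small $\epsilon$ the \'etale map in 2) has an inverse over $\mathcal U\times\{|T|\leq\epsilon\}$ extending the zero section. So the coefficients of $\eta$ converge there. The entries of $\lambda$ are obtained by integrating term by term in $T$. After decreasing $\epsilon$, they therefore lie in the algebra $\mathfrak A$ of this affinoid, and (\ref{lambda}) holds in $(\Omega^f_{\mathfrak A/k'})^{2n}$.

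Choose $N\geq1$ such that $Q=NP$ lies in this affinoid and is so close to the origin that $\log Q$ is given by the formal logarithm. Apply Lemma \ref{derivation} to evaluation at $Q$. We obtain a differential field $(F,\partial)$ with constants $\kappa$, in which $x=\lambda(Q)$ satisfies
$$\partial x+\Theta(\partial)x=\eta(\partial).$$

Let $Y$ be a smooth affine dense open subset of the Zariski closure of $Q$ in the $\kappa$-variety $\cB^\circ$. Then $\kappa(Y)=\kappa(s,Q)\subset F$. The pullback of $\cB$ to $Y$ has a tautological section, which $\sigma$ lifts to $\mathcal E$. Since $\langle Q\rangle=B$, Lemma \ref{monodromy} and Proposition \ref{differential} give
$$\trd_\kappa\kappa(s,Q,x)\geq2n+1.$$
The first $n$ entries of $x$ are the coordinates of $N\log P$. Discarding the other $n$ entries, we get $\trd_\kappa L(P,\log P)\geq n+1$. \qed

\section{Groups of finite $\kappa$-rank}\label{srank}

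\subsection{The rank bound}
A coset contained in $X$ is called {\bf maximal} if it lies in no larger coset contained in $X$.

\begin{proposition}\label{rank}
Let $g=\dim A$. Let $A$ and $X\subset A$ be defined over an algebraically closed field $L\supset\kappa$ with $\trd_\kappa L=t$, and let $\Gamma$ have $\kappa$-rank $r$. Then there is a subset $\Sigma\subset X\cap\widetilde\Gamma$ with the following properties.

1) Every maximal coset in $X$ that meets $\Gamma$ also meets $\Sigma$.

2) The image of $\Sigma$ in $\cV(A)$ spans a space of dimension at most $2g^2(t+gr)$.
\end{proposition}

{\it Proof}. For each abelian subvariety $B$ choose a complement $B^\perp$ up to isogeny. For each maximal coset $P+B\subset X$ with $P\in\Gamma$, choose a point $P^*\in(P+B)\cap B^\perp$. Let $\Sigma$ be the set of the points $P^*$. Then 1) holds.

A positive multiple of $P^*$ is the image of $P$ under an endomorphism of $A$. So $P^*\in\widetilde\Gamma$. Moreover the coordinates of $\log P^*$ lie in the field $L'$ generated over $L$ by the coordinates of $\log\Gamma$, and $\trd_LL'\leq gr$.

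Put $E=\End(A)\otimes\mathbb Q$. Let $P_1,\ldots,P_N\in\Sigma$, with $N\geq1$, be such that the class of each $P_j$ in $\cV(A)$ lies outside the $E$-span of the preceding classes. Since $\dim_{\mathbb Q}E\leq2g^2$, it is enough to prove that $N\leq t+gr$.

Set $\bP_j=(P_1,\ldots,P_j)\in A^j(\Cp)$, and let $L_j$ be the algebraic closure of $L(\bP_j)$, with $L_0=L$. By Lemma \ref{basic} the projection $\langle\bP_j\rangle\to\langle\bP_{j-1}\rangle$ is surjective. Write the identity component of its kernel as $0\times D_j$, with $D_j\subset\langle P_j\rangle$. If $D_j$ were zero, this projection would be an isogeny, and the class of $P_j$ would lie in the $E$-span of the preceding ones. So $D_j\neq0$.

\medskip

{\it Claim}. We have $\trd(L_j/L_{j-1})\leq\dim D_j-1$.

\medskip

Let $Z\subset A$ be the Zariski closure of $P_j$ over $L_{j-1}$. The coset $\bP_j+\langle\bP_j\rangle$ is defined over $L$, and its fiber over $\bP_{j-1}$ is a finite union of translates of $D_j$. Hence $Z\subset P_j+D_j$.

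Let $P_j+B$ be the maximal coset for which $P_j$ was chosen. The condition $z+B\subset X$ on a point $z$ is closed and defined over $L$. So $Z+B\subset X$. If $Z=P_j+D_j$, then $P_j+D_j+B\subset X$. This contradicts maximality, because $0\neq D_j\subset\langle P_j\rangle\subset B^\perp$. The claim follows.

Summing over $j$ gives $\trd_LL_N\leq\dim\langle\bP_N\rangle-N$. Now Theorem \ref{schanuel}, applied to $A^N$, gives
$$\dim\langle\bP_N\rangle+1\leq\trd_\kappa L(\bP_N,\log\bP_N)\leq t+(\dim\langle\bP_N\rangle-N)+gr.$$
So $N<t+gr$. \qed

\subsection{Proof of Theorem \ref{uniform}}
The pairs $(A,X)$ with given $g$ and $D$ are members of finitely many algebraic families defined over $\mathbb Q^{\textup{alg}}$. So in Proposition \ref{rank} we can take $t$ bounded in terms of $g$ and $D$.

Let $\Gamma'\subset\widetilde\Gamma$ be the group generated by $\Sigma$ and $A_\tors$. The kernel of $\Gamma'\to\cV(A)$ lies in $(\widetilde\Gamma\cap A^c)+A_\tors$. So $\Gamma'$ has rank at most $2g^2(t+gr)+s$. By Theorem \ref{ggk}, the set $X\cap\Gamma'$ is covered by at most $c^{1+r+s}$ cosets contained in $X$, with $c=c(g,D)$.

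Each point of $X\cap\Gamma$ lies in a maximal coset, which has the form $P^*+B$ with $P^*\in\Sigma$. The subset $P^*+B_\tors$ of $X\cap\Gamma'$ is Zariski dense in this coset. So $P^*+B$ lies in one of the covering cosets. \qed

\subsection{Constant points}
Let $X^\circ$ be the set of points of $X$ that lie on no coset of positive dimension contained in $X$. The next proposition is a form of the geometric Mordell--Lang theorem \cite{Bu92,Hr96}. We deduce the precise statement that we need from Faltings' theorem.

\begin{proposition}\label{geometric}
If $\Gamma'\subset A(\Cp)$ has finite rank, then $X^\circ\cap(\Gamma'+A^c)$ lies in finitely many translates of $A^c$.
\end{proposition}

{\it Proof}. Assume that $\Sigma\subset X^\circ\cap(\Gamma'+A^c)$ is an infinite set of points that are pairwise incongruent modulo $A^c$. Let $g_0=\dim A_0$ and $m=g_0+2$. Let $\Omega$ be an algebraic closure of the fraction field of the $m$-fold tensor product $\Cp\otimes_\kappa\cdots\otimes_\kappa\Cp$. Let $\sigma_1,\ldots,\sigma_m:\Cp\to\Omega$ be the natural embeddings. Write $A_{(i)}$ and $X_{(i)}$ for the base changes of $A$ and $X$ by $\sigma_i$.

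Let $\Delta$ be the diagonal copy of $A_0$ in $\mathbf A=\prod A_{(i)}$, and set $\iota(P)=(\sigma_iP)_i$. Replacing $\Sigma$ by an infinite subset, we may assume that the Zariski closure $Z$ of $\iota(\Sigma)$ is irreducible. Since $\iota(A^c)\subset\Delta$, the image of $\iota(\Sigma)$ in $\mathbf A/\Delta$ lies in a group of finite rank. By Theorem \ref{ggk}, $Z+\Delta$ is a translate of an abelian subvariety $G\supset\Delta$. In particular $\dim Z\geq\dim G-g_0$.

Let $A'$ be a complement of $A_0$ in $A$. No non-zero isogeny factor of $A'$ descends to $\kappa$, and $\sigma_i(\Cp)\cap\sigma_j(\Cp)=\kappa$ for $i\neq j$. So the varieties $A_0,A'_{(1)},\ldots,A'_{(m)}$ have pairwise no common isogeny factor. Hence
$$G=G_0+\prod_{i=1}^mG_i,\qquad G_0\subset A_0^m,\quad G_i\subset A'_{(i)}.$$

Each permutation of the $\sigma_i$ is induced by an automorphism of $\Omega$ over $\kappa$. The resulting semilinear automorphism of $\mathbf A$ fixes the points $\iota(P)$ and preserves $\Delta$, so it preserves $G$. Therefore $G_1,\ldots,G_m$ have the same dimension. Also $G_0$, which is defined over $\kappa$, is stable under permutations of the coordinates.

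Let $B_0\subset A_0$ be the image of $G_0$ under $(x_i)\mapsto x_1-x_2$. For $b\in B_0$ the group $G_0$ contains $(b,-b,0,\ldots,0)$, all permutations of this point, and $(b,\ldots,b)$. So $G_0\supset B_0^m$. Thus $G$ contains $\prod_{i=1}^mB_i$, where the varieties $B_i=B_0+G_i$ all have the same dimension $e$.

Assume $e>0$ and fix $P\in\Sigma$. The fiber of $Z\to\mathbf A/\prod B_i$ through $\iota(P)$ has dimension at least
$$\dim Z-(\dim G-me)\geq me-g_0.$$
This fiber lies in $\prod_i\big(X_{(i)}\cap(\sigma_iP+B_i)\big)$, which has dimension at most $m(e-1)$ because $P\in X^\circ$. So $m\leq g_0$, a contradiction.

Hence $e=0$, which means that $G=\Delta$. For $P,P'\in\Sigma$ we get $P-P'\in A_0(\Cp)$ and $\sigma_1(P-P')=\sigma_2(P-P')$. So $P-P'\in A^c$, contrary to the choice of $\Sigma$. \qed

\subsection{Proof of Theorem \ref{structure}}
We use induction on $\dim X$ and may assume that $X$ is irreducible. Let $B$ be the identity component of the stabilizer of $X$ and put $\overline X=X/B\subset A/B$. By \cite[Thm. 4]{Ka80} and the finiteness of the stabilizer of $\overline X$, the complement of $\overline X^\circ$ is a proper closed subset of $\overline X$. The induction hypothesis applies to its preimage $X'\subsetneq X$.

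The image $\overline\Gamma$ of $\Gamma$ in $A/B$ has finite $\kappa$-rank, and each point of $\overline X^\circ$ is a maximal coset. By Propositions \ref{rank} and \ref{geometric}, the set $\overline X^\circ\cap\overline\Gamma$ lies in finitely many translates of $(A/B)^c$. This last group is the image of $A^c$. So $(X\setminus X')\cap\Gamma$ lies in finitely many sets $a_i+B(\Cp)+A^c$.

Let $Y_i\subset A_0$ be the Zariski closure of $\{y\in A^c\mid a_i+y\in X\}$. Then $Y_i$ is defined over $\kappa$ and $a_i+B+Y_i\subset X$. The intersection of $X$ with $a_i+B(\Cp)+A^c$ equals $a_i+B(\Cp)+Y_i(\kappa)$. \qed

\section{Kernels of $\delta$-characters}\label{sdelta}

\subsection{Definitions}
In this section $p$ is odd and we use the notation of \cite[Sec. 2]{BM21}. Put $K=R[1/p]$. The field $\Ka$ is the union of the fields $K_\pi=K(\pi)$, where $\pi$ runs over the roots of Eisenstein polynomials over $\mathbb Z_p^{\textup{ur}}$ with $\Qp(\pi)/\Qp$ Galois. We have $R_\pi=R[\pi]$, and $\pi'|\pi$ means $K_\pi\subset K_{\pi'}$.

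Let $\Phi=(\phi_1,\ldots,\phi_n)$ be continuous automorphisms of $\Ka$ that induce the $p$-th power map on the residue field. They preserve each $R_\pi$ and extend to $\Cp$. For a word $\mu$ in $1,\ldots,n$ we write $\phi_\mu$ for the corresponding product.

Let $\cA/R_\pi$ be an abelian scheme of relative dimension $g$, with jet spaces $J^m_{\pi,\Phi}(\cA)$. A {\bf $\delta_\pi$-character} is a homomorphism $\psi:J^m_{\pi,\Phi}(\cA)\to\widehat{\mathbb G_a}$. Choose coordinates $T=(T_1,\ldots,T_g)$ at the origin, and let $\ell=(\ell_1,\ldots,\ell_g)$ be the formal logarithm. Over $K_\pi$ the series $\phi_\mu\ell_j(T)$, with $|\mu|\leq m$, are additive coordinates on the formal group of the jet space. So $\psi$ has a unique expansion
\begin{equation}\label{symbol}
\psi=\sum_{\mu,j}\lambda_{\mu,j}\,\phi_\mu\ell_j(T),\qquad\lambda_{\mu,j}\in K_\pi,
\end{equation}
and the coefficients determine $\psi$.

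\begin{definition}\label{kernel}
Let $\psi^{\Cp}:A(\Cp)\to\Cp$ be the homomorphism
$$\psi^{\Cp}(P)=\sum_{\mu,j}\lambda_{\mu,j}\,\phi_\mu(\log_jP),$$
where $\log_j$ is the $j$-th coordinate of $\log$. The {\bf Manin kernel} $A^\sharp$ is the intersection of the kernels of $\psi^{\Cp}$, over all $\delta_\pi$-characters $\psi$ of all orders.
\end{definition}

The map $\psi^{\Cp}$ extends the map induced by $\psi$ on $\cA(R_\pi)$. For $g=1$ it is the extension constructed in \cite[Sec. 3.2]{BM21}.

A character for $\phi_1$ alone pulls back to a character for $\Phi$ with the same expansion. So the Manin kernel for $\Phi$ is contained in the one for $\phi_1$. From now on we may therefore assume that $\Phi=(\phi)$. We take for $k$ the fixed field of $\phi$ in $\Cp$.

\begin{example}
The field $k$ has infinite dimension over $\Qp$, because the absolute Galois group of $\Qp$ has no open procyclic subgroup. Let $\cA$ be an ordinary elliptic curve whose Serre--Tate parameter has logarithm $\beta\neq0$. The formula for the symbols in \cite[Sec. 7.6]{BM21} shows that, in the canonical coordinate, $\log A^\sharp$ contains $k\beta$. So $A^\sharp$ has infinite dimension over $\Qp$, and no non-zero abelian integral vanishes on it.
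\end{example}

\subsection{Size and functoriality}

\begin{lemma}\label{size}
The $k$-vector space spanned by $\log A^\sharp$ has dimension at most $2g$.
\end{lemma}

{\it Proof}. We first recall the count of characters from \cite{Bu95} and \cite[Sec. 5.1]{BM21}. Let $\mathcal N^m$ be the kernel of $J^m_{\pi,\phi}(\cA)\to\widehat\cA$. For large $N$ the series
$$p^N(\phi^i\ell_j(T))|_{T=0},\qquad1\leq i\leq m,\quad1\leq j\leq g,$$
are $gm$ linearly independent homomorphisms $\mathcal N^m\to\widehat{\mathbb G_a}$. The obstruction to extending such a homomorphism to the jet space is linear and lies in $H^1(\cA,\mathcal O)$, which has rank $g$. So there are at least $g(m-1)$ independent characters of order at most $m$. By (\ref{symbol}), the vectors
$$v^{[m]}=(v,\phi v,\ldots,\phi^mv)\in\Cp^{g(m+1)},\qquad v\in\log A^\sharp,$$
therefore lie in a $\Cp$-linear subspace of dimension at most $2g$.

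Let $v_1,\ldots,v_e\in\log A^\sharp$ be linearly independent over $k$. The spaces of $\Cp$-linear relations among $v_1^{[m]},\ldots,v_e^{[m]}$ decrease with $m$, so they stabilize at a space $\mathcal R$. This space is stable under $\phi^{-1}$. Suppose $\mathcal R\neq0$, and take a non-zero relation of minimal support with one coefficient equal to $1$. It is fixed by $\phi^{-1}$, so it has coefficients in $k$, which is impossible. Hence $\mathcal R=0$ and $e\leq2g$. \qed

\begin{lemma}\label{functorial}
Let $\pi'|\pi$ and let $f:\cA\otimes R_{\pi'}\to\cA'$ be a homomorphism of abelian schemes over $R_{\pi'}$. Then every $\delta_{\pi'}$-character of $\cA'$ vanishes on $f(A^\sharp)$. In particular $A^\sharp$ is stable under $\End(A)$.
\end{lemma}

{\it Proof}. Composing with $f$, we reduce to the case of a $\delta_{\pi'}$-character $\psi'$ of $\cA\otimes R_{\pi'}$. There is a natural homomorphism
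$$J^m_{\pi,\phi}(\cA)\otimes R_{\pi'}\to J^m_{\pi',\phi}(\cA\otimes R_{\pi'})$$
compatible with $\phi$; cf. \cite[Sec. 2.5]{BM21}. Write the pullback of $\psi'$ as $\sum e_i\psi_i$, where $(e_i)$ is a basis of $R_{\pi'}$ over $R_\pi$. The group law is defined over $R_\pi$, so each $\psi_i$ is a $\delta_\pi$-character. Comparing expansions gives $\psi'^{\,\Cp}=\sum e_i\psi_i^{\Cp}$, which vanishes on $A^\sharp$.

The last assertion follows because each endomorphism of $A$ extends to $\cA\otimes R_{\pi'}$ for some $\pi'$. \qed

\subsection{Absence of constant points}

\begin{lemma}\label{noconstants}
The group $A^\sharp\cap A^c$ is torsion.
\end{lemma}

{\it Proof}. Every element of $\kappa$ is fixed by a power of $\phi$, since $\phi$ permutes its conjugates over $k$. Let $x\in K_{\pi'}\cap\kappa$, and expand $x$ in the basis of powers of $\pi'$ over $K$. Some power of $\phi$ fixes both $x$ and $\pi'$. It then fixes the coefficients, which are therefore algebraic over $\Qp$. Thus $\Ka\cap\kappa=\Qpa$.

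The variety $A_0$ descends both to $\Ka$ and to $\kappa$. Looking at its point in a fine moduli space, we see that it descends to $\Qpa$. It has potentially good reduction. So it comes from an abelian scheme $\cA_0$ over the ring of integers of a finite Galois extension $k_0$ of $\Qp$. Choose $\pi'|\pi$ with $k_0\subset K_{\pi'}$, and a homomorphism $f:\cA\otimes R_{\pi'}\to\cA_0\otimes R_{\pi'}$ that restricts to multiplication by a positive integer on $A_0$.

Choose $a\geq1$ such that $\phi^a$ is the identity on $k_0$. Let $\chi$ be the characteristic polynomial of the $p^a$-power Frobenius endomorphism of the special fiber of $\cA_0$. For large $m$ the powers of $\phi^a$ define homomorphisms from $J^m_{\pi',\phi}(\cA_0\otimes R_{\pi'})$ to the formal completion of $\cA_0\otimes R_{\pi'}$. Modulo $\pi'$ they are the projection followed by the powers of that Frobenius endomorphism. So the homomorphism $\chi(\phi^a)$ vanishes modulo $\pi'$.

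Let $\ell_j$ now denote the formal logarithms of $\cA_0$, in coordinates defined over $k_0$. For large $N$ the functions $p^N\ell_j\circ\chi(\phi^a)$ are then $\delta_{\pi'}$-characters, with expansions $p^N\chi(\phi^a)\ell_j(T)$.

Let $P\in A^\sharp\cap A^c$ and let $v\in\kappa$ be a coordinate of $\log P$ in $\Lie A_0$. Lemma \ref{functorial} gives $\chi(\phi^a)v=0$. We also have $(\phi^{ab}-1)v=0$ for some $b\geq1$. By Weil's theorem the roots of $\chi$ have complex absolute value $p^{a/2}$. So $\chi(z)$ and $z^b-1$ are coprime in $\mathbb Q[z]$, and $v=0$. Hence $P$ is torsion. \qed

\subsection{Proof of Theorem \ref{main}}
Let $\Gamma=A^\sharp+\Gamma_0$. By Lemma \ref{size} its $\kappa$-rank is at most $2g+\rho$. The group $A^\sharp$ equals its own division hull and is stable under $\End(A)$, by Lemma \ref{functorial}. So $\widetilde\Gamma=A^\sharp+\widetilde\Gamma_0$, where $\widetilde\Gamma_0$ has rank at most $2g^2\rho$.

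By Lemma \ref{noconstants} the map $\widetilde\Gamma\cap A^c\to\widetilde\Gamma/A^\sharp$ has torsion kernel. So $\widetilde\Gamma\cap A^c$ has rank at most $2g^2\rho$. We conclude by Theorem \ref{uniform}, whose constant depends on neither $p$ nor $k$. \qed

\section{Curves}\label{scurves}

In this section $k=\Qp$ and $\kappa=\Qpa$, and we prove Theorem \ref{curves}.

\begin{lemma}\label{products}
Let $X_j\subset J_j$ be finitely many curves of genus $g$ in their Jacobians, defined over an algebraically closed field $L\supset\kappa$. Let $\bP=(P_j)\in\prod X_j(\Cp)$. Then
$$\dim\langle\bP\rangle\geq g\cdot\trd_LL(\bP).$$
If $P_j\notin X_j(L)$ then $\langle\bP\rangle$ surjects onto $J_j$.
\end{lemma}

{\it Proof}. Let $I$ be a set of indices such that $\bP_I=(P_j)_{j\in I}$ is a generic point of $\prod_IX_j$ over $L$. By Lemma \ref{basic}, the variety $\prod_IX_j$ lies in $\bP_I+\langle\bP_I\rangle$. So $\langle\bP_I\rangle=\prod_IJ_j$, and this is a quotient of $\langle\bP\rangle$. Take $I$ maximal for the first assertion and $I=\{j\}$ for the second. \qed

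\subsection{Proof of Parts 1 and 2}
In Theorem \ref{structure} all $B_i$ are zero, because $g\geq2$. If some $Y_i$ has positive dimension, then $X$ is a translate of a curve defined over $\kappa$. This proves Part 1.

For Part 2 we may translate by a point of $X\cap\Gamma$ and assume $0\in X$. Then $X\subset J$ is defined over an algebraically closed field $L$ with $\trd_\kappa L\leq3g-2$. Let $\bP$ be a finite tuple of points of $X\cap\Gamma$, and put $n=\dim\langle\bP\rangle$. If $n>0$, Theorem \ref{schanuel} and Lemma \ref{products} give
$$n+1\leq(3g-2)+\frac ng+gr.$$
So in all cases
$$\frac ng\leq3+\frac{gr}{g-1}\leq2r+3.$$

By Lemma \ref{basic}, the span in $\cV(J)$ of the entries of $\bP$ has dimension at most the rank of $\Hom(\langle\bP\rangle,J)$. This rank is at most $2gn\leq2g^2(2r+3)$. If $\End(J)=\mathbb Z$, then $\langle\bP\rangle$ is isogenous to $J^{n/g}$ and the rank is $n/g$. Since $J^c=0$, the set $X\cap\Gamma$ generates a group of rank at most $\rho$. We conclude by Theorem \ref{yu}. \qed

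\subsection{Proof of Part 3}
Assume that $X\cap\Gamma$ is infinite. By Theorem \ref{structure}, infinitely many of its points lie in a single translate of $J(\kappa)$. Translating by one of them, we may assume that $X\subset J$ is defined over $\kappa$ and that $X(\kappa)\cap\Gamma$ is infinite. Let $V$ be the $\Qp$-span of $\log(\Gamma\cap J(\kappa))$. Choose a finite Galois extension $k'$ of $\Qp$ over which $X$ and $J$ are defined, with $V\subset(\Lie J)(k')$.

If $P\in X(\kappa)\cap\Gamma$, then its conjugates over $k'$ have the same logarithm as $P$. So they lie in $X\cap(P+J_\tors)$. By Theorem \ref{ggk} the size of this set is bounded independently of $P$. The field $k'$ has only finitely many extensions of bounded degree. After enlarging $k'$, all these points therefore lie in the compact set $X(k')$.

Infinitely many of them lie in one small closed disc $u\mapsto P(u)$, $|u|\leq1$, defined over $k'$, on which $\log P(u)$ is a convergent series $\ell(u)$. For $\sigma\in\operatorname{Gal}(k'/\Qp)$ we have the conjugate disc $P^\sigma(u)$ in $X^\sigma$, with logarithm $\ell^\sigma(u)$. Let $e_1,\ldots,e_d$ be a $\mathbb Z_p$-basis of the ring of integers of $k'$, and put $u_\sigma=\sum\sigma(e_i)z_i$. Let $W\subset\bigoplus_\sigma\Lie J^\sigma$ be the span of the vectors $(\sigma v)_\sigma$ with $v\in V$. This subspace is defined over $k'$ and has dimension at most $r$.

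The condition $(\ell^\sigma(u_\sigma))_\sigma\in W$ defines a closed analytic subset of the unit polydisc with coordinates $z_i$. It contains infinitely many points of $\mathbb Z_p^d$, and so does one of its irreducible components. Each $u_\sigma$ is injective on $\mathbb Z_p^d$, hence non-constant on that component. Choose a smooth $\kappa$-point of the component at which all $du_\sigma$ are non-zero. Through this point choose a small analytic disc in the component, defined over a finite extension of $k'$, on which no $u_\sigma$ is constant.

Evaluate at a value of the parameter of this disc that lies outside $\kappa$. By Weierstrass preparation, the values of all the $u_\sigma$ lie outside $\kappa$. We obtain a point
$$\bP=(P^\sigma(u_\sigma))_\sigma\in\prod_\sigma X^\sigma(\Cp)$$
with $\log\bP\in W$, none of whose entries is defined over $\kappa$.

Put $n=\dim\langle\bP\rangle$. By Lemma \ref{products} we have $n\geq h(J)$ and $\trd_\kappa\kappa(\bP)\leq n/g$. Theorem \ref{schanuel}, with $L=\kappa$, gives $n+1\leq n/g+r$. Hence $r\geq1+\frac{g-1}{g}h(J)$, contrary to the hypothesis. \qed

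\end{document}
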